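\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Exponential Lower Bounds for Outer-Product-Free Cuts and Branch-and-Cut at Every Moment Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves unconditional lower bounds on the work needed to certify a bound in polynomial optimization. We give one explicit family of quadratically constrained programs, of size polynomial in $n$, that is hard at every level of the moment hierarchy. A branch-and-cut proof of any positive lower bound must use either a moment matrix of order at least $2^{n^2}$ or at least $n^{n/4}$ cuts, whereas enumeration needs $n^{O(n)}$. The proof may branch on arbitrary polynomial disjunctions, and may use sum-of-squares cuts, product cuts, and strengthened intersection cuts from all second-order cone outer-product-free sets. A similar degree--length bound holds for dynamic Positivstellensatz proofs. We also obtain exponential bounds for intersection cuts from arbitrary outer-product-free sets at any fixed level, and for arbitrary liftings computed by programs of a prescribed polynomial length. The main tool is a switching lemma for real polynomials of large degree on a clustered grid.
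\end{abstract}

\section{Introduction}
Consider the polynomial optimization problem
\begin{alignat*}{2}
\min\ & p_0(x)\\
(\mathbf{PO})\ \ \text{s.t. } & p_i(x)\ge 0, &\quad i=1,\dots,M.
\end{alignat*}
A global solver certifies a lower bound for $\mathbf{PO}$ by lifting, cutting and branching. It chooses a level $r$, collects the $n_r$ monomials of degree at most $r$ in a vector $m_r$, and sets $X=m_rm_r^T$. The feasible region becomes $S\cap P$, where $P$ is a polyhedron and $S$ is the set of symmetric outer products. Dropping the rank condition gives the moment relaxation \cite{Las}.

Bienstock, Chen and Mu\~noz \cite{BCM} showed how to strengthen $P$ with intersection cuts \cite{Bal} from \emph{outer-product-free} sets, the closed convex sets whose interior misses $S$. In their experiments these cuts often close more of the gap than the semidefinite relaxation does. Later work has enlarged the supply of such sets, up to a description of all maximal sets that are free of one quadratic \cite{MS,MPS}. Other methods use disjunctions in the lifted space \cite{SBL}, generate polynomial inequalities dynamically \cite{GVA}, or combine sums of squares with branching \cite{ADHS}. This paper concerns how many steps such methods need when the level, the cuts and the disjunctions are all chosen as well as possible.

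Lower bounds for the moment hierarchy \cite{Gri,GV} do not settle the question. A cutting plane method reuses its own cuts, and this gives short proofs of low degree for standard instances that are hard for the hierarchy \cite{GHP,Ats}. For linear inequalities, exponential bounds are known for Chv\'atal--Gomory cuts \cite{Pud97}, split cuts \cite{Das}, and branch-and-bound with general disjunctions \cite{GP}. Sheshadri \cite{She} has announced one for Lov\'asz--Schrijver proofs with squares, a system in which only linear inequalities are multiplied. For inequalities of higher degree there are bounds on tree-like proofs, which never reuse a derived inequality \cite{BPS,REGR}, and conditional bounds on stronger systems \cite{AGHT}. We know of no published superpolynomial bound for proofs that multiply and reuse nonlinear inequalities.

We prove such bounds, and the main one does not fix the degree. The instances are explicit quadratically constrained programs of size $n^{O(1)}$ with optimal value $1$. Each bound applies to proving that the optimal value is positive.
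\begin{enumerate}
\item For one family of instances and \emph{every} level $r$, a branch-and-cut proof has $n_r\ge 2^{n^2}$ or at least $n^{n/4}$ cuts (Theorem~\ref{thm:levels}). All the outer-product-free intersection cuts constructed in \cite{BCM} are allowed, together with sum-of-squares cuts and arbitrary polynomial branching. The number of cuts is tight up to the constant in the exponent.
\item For the same family, a dynamic Positivstellensatz proof has degree above $n^4$ or length above $n^{n-4}$ (Corollary~\ref{cor:pc}).
\item At any fixed level, $2^{n^{1-\delta}}$ cuts are needed even if \emph{every} outer-product-free set is available. The same holds in any lifted space computed by a program with $n^c$ steps, which may have exponential degree and may extract binary digits (Theorem~\ref{thm:general}). Here the family depends on $\delta$ and on the level or on $c$.
\end{enumerate}
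Coefficients are arbitrary real numbers and arithmetic is free, so these are not bounds on bit complexity. They do concern exact certificates: repeated squaring places the relevant points doubly exponentially close together. At a fixed level, rational data of polynomial length suffice (Proposition~\ref{prop:bits}).

The instances hide the pigeonhole principle. Each variable ranges over many tiny clusters, and its position inside its cluster is a colour. We choose one cluster per variable at random and show that every step of a short proof then depends on few colours. The plan of a restriction followed by an adversary argument is classical \cite{Has,BP,Pud00}, and our proof format follows \cite{GGKS}. Spread families come from work on sunflowers \cite{ALWZ}, and were used for lifting theorems in \cite{LMMPZ}. Rapidly decreasing sequences serve as generic points in \cite{BCSS}, and hitting sets for polynomials with few parameters go back to \cite{HS}. The new ingredient is a description of the clusters on which a polynomial of large degree can change sign (Propositions~\ref{prop:covera} and~\ref{prop:coverb}).

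Section~\ref{sec:inst} defines the instances and a general notion of proof. Section~\ref{sec:cells} proves the switching lemma, and Section~\ref{sec:main} derives the general lower bound. Section~\ref{sec:bc} applies it to branch-and-cut. Section~\ref{sec:conc} discusses what remains open.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. The restriction of a vector $b$ to an index set $J$ is $b_J$. The sum of the absolute values of the coefficients of a polynomial $F$ is $\|F\|_1$. Signs take values in $\{-1,0,1\}$. We use the Schwartz--Zippel lemma \cite{Sch}: a nonzero polynomial of total degree $e$ vanishes on at most a fraction $e/q$ of a grid with $q$ values in each coordinate. The parameter $\Delta$ is always larger than a suitable absolute constant.

\section{Hard Instances and Exclusion Sequences}\label{sec:inst}

\subsection{The Instances}
Fix integers $2\le w<n\le\Delta$, and put
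\[
Q=\Big\lfloor\frac{n-1}{w-1}\Big\rfloor,\qquad h=\Delta^8,\qquad R=nh,\qquad B=2^{\Delta^4}.
\]
Let $u_j=2^{-B^j}$ for $j\in[R]$, and let $\epsilon=2^{-B^{R+1}}$. For $i\in[n]$, $\beta\in[h]$ and $a\in[Q]$, define
\[
u_{i,\beta}=u_{(i-1)h+\beta},\qquad v(i,\beta,a)=u_{i,\beta}+a\epsilon .
\]
We call $\beta$ the \emph{cluster} and $a$ the \emph{colour} of this value. Let $A_i$ be the set of all values $v(i,\beta,a)$. Distinct elements of $A_i$ differ by at least $\epsilon$.

Let $L=\Delta^4(R+1)$. The problem $\mathbf{PH}(n,w,\Delta)$ has variables $x_1,\dots,x_n$, $y_0,\dots,y_{L+1}$ and $\tau$, all in $[0,1]$:
\begin{subequations}
\begin{align}
\min\ &\tau\nonumber\\
\text{s.t. }& 2y_0=1,\qquad y_{l+1}=y_l^2 && 0\le l\le L,\label{eq:chain}\\
&\min A_i\le x_i\le\max A_i && i\in[n],\label{eq:bounds}\\
&(x_i-v)(x_i-v')\ge0 && v<v'\text{ consecutive in }A_i,\label{eq:gaps}\\
&\sum_{i\in J}\big(x_i-v(i,\beta_i,a)\big)^2\ge(1-\tau)y_{L+1} && |J|=w,\ \beta\in[h]^J,\ a\in[Q].\label{eq:coll}
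\end{align}
\end{subequations}
Constraints \eqref{eq:chain} force $y_l=2^{-2^l}$. Hence $u_j=y_{j\Delta^4}$, $\epsilon=y_L$ and $\epsilon^2=y_{L+1}$, and we write each element of $A_i$ as the corresponding linear form in $y$. All constraints are then quadratic with small integer coefficients. For constant $w$ and $\Delta=n^{O(1)}$ the encoding length is $n^{O(1)}$. The number $N$ of variables does not depend on $w$.

Constraints \eqref{eq:bounds} and \eqref{eq:gaps} say that $x_i\in A_i$. Since $n>(w-1)Q$, some $w$ of the $x_i$ share a colour, and then \eqref{eq:coll} forces $\tau=1$. So the optimal value is $1$.

Let $\Omega=A_1\times\dots\times A_n$. We identify $x\in\Omega$ with the point in which $y$ has its forced value and $\tau=0$. Every function of the variables thus becomes a function on $\Omega$. The \emph{violation set} of a constraint is the set of points of $\Omega$ that violate it. For \eqref{eq:coll} this is
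\[
\{x\in\Omega: x_i=v(i,\beta_i,a)\ \text{for all }i\in J\},
\]
and for the other constraints it is empty.

\subsection{Exclusion Sequences}
A proof of a positive lower bound must rule out every point of $\Omega$. We record only the region that each step rules out.

\begin{definition}
An \emph{exclusion sequence} of \emph{fan-in} $k$ and \emph{length} $s$ is a list $T_1,\dots,T_s$ of subsets of $\Omega$ with $T_s=\Omega$. Each $T_j$ must lie in the union of at most $k$ sets, each of which is a violation set or an earlier member of the list.
\end{definition}

No justification is required for the inclusions, so every sound rule with $k$ premises is allowed. The sets themselves must be restricted, since otherwise we could add the violation sets one at a time.

\begin{definition}\label{def:zone}
A set $T\subseteq\Omega$ is a \emph{zone} if one of the following holds.
\begin{enumerate}
\item[(a)] Membership in $T$ is determined by the signs of finitely many nonzero real polynomials in $x$, whose product has degree at most $\Delta$ in each variable.
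\item[(b)] For some $\theta\in\mathbb R^\Delta$, membership in $T$ is determined by the signs of all the numbers $F(x,\theta)$, where $F$ ranges over the integer polynomials with $\deg F\le2^\Delta$ and $\|F\|_1\le2^{2^\Delta}$.
\end{enumerate}
\end{definition}

Type (a) allows exponentially many real coefficients. Type (b) allows exponential degree.

\section{Zones on Small Cells}\label{sec:cells}
For $I\subseteq[n]$ and $b\in[h]^I$, write $u(b)=(u_{i,b_i})_{i\in I}$. The \emph{cell} of $b$ consists of the points $u(b)+\epsilon z$ with $z\in[Q]^I$. It lies in the \emph{box} $u(b)+[0,Q\epsilon]^I\subseteq[0,1]^I$.

A \emph{restriction} of a zone to $I$ is obtained by fixing each $x_i$ with $i\notin I$ to a value in $A_i$. We call $b\in[h]^I$ \emph{mixed} if its cell meets both the restriction and its complement.

A \emph{kernel} is a vector $K\in[h]^J$ with $\emptyset\ne J\subseteq I$. Its \emph{size} is $|J|$, and it \emph{covers} $b$ if $b_J=K$. A family of kernels is \emph{small} if it has at most $\Delta^{5j}$ members of size $j$, for every $j\ge1$. We show that the mixed vectors are always covered by a small family.

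\subsection{Motivating Example}
A polynomial of degree $\Delta$ in one variable has zeros in at most $\Delta$ of the $h$ boxes. So it sees the colour in a random cluster with probability at most $\Delta/h$. This is too large for a union bound over exponentially many zones. We need each further colour that a zone depends on to cost a further small factor.

That would fail if the clusters were equally spaced. An inequality $x_1+\dots+x_n\ge\theta$ could then split an inverse-polynomial fraction of the cells, and depend on all $n$ colours in each of them. The centres $u_j$ are chosen to exclude such coincidences for all zones at once.

\subsection{Two Elementary Estimates}
\begin{lemma}\label{lem:dom}
Let $F\ne0$ be an integer polynomial of degree at most $E\ge1$ in each variable. Let $r_1,r_2,\dots$ be nonzero reals, and put $\lambda_l=\big|\log|r_l|\big|$. Suppose that $\lambda_1\ge2\log(2\|F\|_1)$ and $\lambda_{l+1}\ge4E\lambda_l$ for all $l$. Then $|F(r)|\ge\frac12|r^\gamma|$ for some monomial $r^\gamma$ of $F$.
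\end{lemma}
\begin{proof}
Take two distinct monomials of $F$, and let $l$ be the last index at which their exponents differ. The logarithms of their absolute values at $r$ differ by at least
\[
\lambda_l-E\sum_{l'<l}\lambda_{l'}\ge\lambda_l/2\ge\log(2\|F\|_1).
\]
So the largest monomial exceeds every other by a factor $2\|F\|_1$, and its coefficient has absolute value at least $1$.
\end{proof}

\begin{lemma}\label{lem:remez}
Let $\mathcal M\subseteq\{0,\dots,\Delta\}^I$ have $D$ elements, and let $b^1,\dots,b^D\in[h]^I$. Suppose that the matrix $V=\big(u(b^l)^\alpha\big)_{l\in[D],\,\alpha\in\mathcal M}$ satisfies
\[
|\det V|>D!\,n\Delta DQ\,\epsilon .
\]
Then no nonzero polynomial with exponents in $\mathcal M$ has a zero in each of the boxes of $b^1,\dots,b^D$.
\end{lemma}
\begin{proof}
Suppose that $p$ does. Scale it so that its largest coefficient has absolute value $1$. Its partial derivatives are at most $\Delta D$ in absolute value on $[0,1]^I$. Hence $|p(u(b^l))|\le n\Delta DQ\epsilon$ for every $l$. The entries of $V$ lie in $[0,1]$, so by Cramer's rule every coefficient of $p$ is at most $D!\,n\Delta DQ\epsilon/|\det V|<1$ in absolute value. This is a contradiction.
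\end{proof}

\subsection{Polynomials with Arbitrary Coefficients}
Put $\lambda=4n^2\Delta$. A nonempty set $Z\subseteq[h]^I$ is \emph{spread} if every kernel of size $j$ covers at most $\lambda^{-j}|Z|$ of its elements, for every $j$.

\begin{lemma}\label{lem:spread}
Let $Z$ be spread, and let $p\ne0$ be a real polynomial in $x_I$ of degree at most $\Delta$ in each variable. Then $p$ has no zero in the box of some $b\in Z$.
\end{lemma}
\begin{proof}
Let $\nu=|I|$, $\mathcal M=\{0,\dots,\Delta\}^I$ and $D=|\mathcal M|$. Introduce an indeterminate $\xi_{i,\beta}$ in place of each $u_{i,\beta}$, and write $\xi(b)=(\xi_{i,b_i})_{i\in I}$. We first show that the matrix
\[
V(\xi)=\big(\xi(b)^\alpha\big)_{b\in Z,\ \alpha\in\mathcal M}
\]
has rank $D$ for some value of $\xi$.

Let $q=2n\Delta$. Choose the $\xi_{i,\beta}$ independently and uniformly from $[q]$. Choose $b,b'$ independently and uniformly from $Z$, and let $G$ be the set of coordinates on which they agree. Then
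\[
\Pr[\xi(b)=\xi(b')]=q^{-\nu}\,\mathbb E\,q^{|G|}
\le q^{-\nu}\sum_{J\subseteq I}q^{|J|}\Pr[b_J=b'_J]
\le q^{-\nu}\Big(1+\frac q\lambda\Big)^{\nu}<2q^{-\nu},
\]
since $q/\lambda=1/(2n)$. Fix a value of $\xi$ for which the probability over $b,b'$ is below $2q^{-\nu}$. By the Cauchy--Schwarz inequality, $\xi(b)$ takes more than $q^\nu/2$ values as $b$ ranges over $Z$. A nonzero polynomial with exponents in $\mathcal M$ has total degree at most $n\Delta$, so it vanishes on at most half of $[q]^I$. Hence none vanishes at all the points $\xi(b)$, and $V(\xi)$ has rank $D$.

It follows that some $D\times D$ minor of $V(\xi)$ is a nonzero integer polynomial $F$ in the indeterminates. It has total degree at most $E=n\Delta D$, and $\|F\|_1\le D!$. Since $D\le2^{\Delta^2}$, both $E$ and $\log D!$ are $2^{O(\Delta^2)}$, while $B=2^{\Delta^4}$. So Lemma~\ref{lem:dom} applies at $(u_1,\dots,u_R)$, and gives
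\[
|F(u)|\ge\tfrac12u_R^E>D!\,EQ\,u_R^B=D!\,n\Delta DQ\,\epsilon .
\]
Now apply Lemma~\ref{lem:remez} to the rows of this minor.
\end{proof}

\begin{proposition}\label{prop:covera}
For every restriction of a zone of type (a), the mixed vectors are covered by a small family of kernels.
\end{proposition}
\begin{proof}
Restrict the defining polynomials, discard those that become identically zero, and let $p$ be the product of the rest. If $p$ has no zero in a box, then every factor has constant sign there. So it suffices to cover the set $Z$ of vectors whose box contains a zero of $p$.

By Lemma~\ref{lem:spread}, no subset of $Z$ is spread. While some of $Z$ remains uncovered, we can therefore choose a kernel, of some size $j$, that covers more than a fraction $\lambda^{-j}$ of the remainder. Since $|Z|\le h^n$, kernels of size $j$ are chosen at most $1+\lambda^jn\ln h$ times. As $\lambda\le4\Delta^3$ and $n\ln h\le8\Delta\ln\Delta$, this is at most $\Delta^{5j}$.
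\end{proof}

\subsection{Polynomials with Few Parameters}
Let $\mathcal F$ be the set of integer polynomials $c$ in $2\Delta$ variables with $\deg c\le2^\Delta$ and $\|c\|_1\le2^{2^\Delta}$. Given $\theta'\in\mathbb R^{2\Delta}$, call $j\in[R]$ \emph{special} if there are $c,c'\in\mathcal F$, both nonzero at $\theta'$, with
\[
B^{j-1/3}\le\log\left|\frac{c(\theta')}{c'(\theta')}\right|\le B^{j+1/3}.
\]
The next lemma is a quantitative form of the fact that the rank of a valuation is bounded by the transcendence degree.

\begin{lemma}\label{lem:special}
At most $2\Delta$ indices are special.
\end{lemma}
\begin{proof}
Put $\sigma=2\Delta$, and suppose that $j_1<\dots<j_{\sigma+1}$ are special, with ratios $r_l=c_l(\theta')/c'_l(\theta')$. Let $E=2^{4\Delta^2}$. Consider the $G=(E+1)^{\sigma+1}$ polynomials
\[
\prod_{l=1}^{\sigma+1}c_l^{\,e_l}(c'_l)^{E-e_l},\qquad 0\le e_l\le E .
\]
Each has degree at most $(\sigma+1)2^\Delta E\le2^{2\Delta}E$, and coefficients at most $H=2^{2^{2\Delta}E}$ in absolute value. They lie in a space of dimension at most $\big(2^{2\Delta}(E+1)\big)^\sigma<G$, so they are linearly dependent. By Cramer's rule there is a dependence with integer coefficients at most $G!\,H^G$ in absolute value.

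Evaluate this dependence at $\theta'$ and divide by $\prod_lc'_l(\theta')^E$. We obtain $F(r_1,\dots,r_{\sigma+1})=0$, where $F\ne0$ is an integer polynomial of degree at most $E$ in each variable and $\log\|F\|_1=2^{O(\Delta^3)}$. But $\log|r_1|\ge B^{2/3}$ and $\log|r_{l+1}|\ge B^{1/3}\log|r_l|$. This contradicts Lemma~\ref{lem:dom}.
\end{proof}

\begin{proposition}\label{prop:coverb}
For every restriction of a zone of type (b), the mixed vectors are covered by at most $2\Delta$ kernels of size one.
\end{proposition}
\begin{proof}
Let $\theta'$ consist of $\theta$ and the fixed values of $x_i$ for $i\notin I$, padded with zeros. Each defining polynomial takes the form $\sum_\alpha c_\alpha(\theta')x_I^\alpha$ with $c_\alpha\in\mathcal F$. Suppose that none of the indices $(i-1)h+b_i$, for $i\in I$, is special. By Lemma~\ref{lem:special} it suffices to show that $b$ is not mixed.

Let $x_I$ lie in the box of $b$. If coordinate $i$ has index $j$, then $-\log x_i\in[B^j-1,B^j]$, and different coordinates have different indices. Take two nonzero terms, with exponents $\alpha\ne\alpha'$. Let $j$ be the largest index of a coordinate on which $\alpha$ and $\alpha'$ differ. Since $\|\alpha-\alpha'\|_1\le2^{\Delta+1}$,
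\[
B^j/2\le\big|\log x_I^{\alpha-\alpha'}\big|\le2^{\Delta+1}B^j .
\]
If the two terms were within a factor $2^{B/4}$ in absolute value, then $\big|\log|c_\alpha(\theta')/c_{\alpha'}(\theta')|\big|$ would lie in $[B^j/4,\,2^{\Delta+2}B^j]$. This would make $j$ special.

So any two nonzero terms differ by a factor above $2^{B/4}$, and there are at most $2^{2^\Delta}<2^{B/4}$ terms. Hence the polynomial is identically zero or has no zero in the box. In both cases its sign is constant on the cell.
\end{proof}

\subsection{The Switching Lemma}
For $b\in[h]^n$ and $T\subseteq\Omega$, let $T^b=\{z\in[Q]^n:u(b)+\epsilon z\in T\}$. A \emph{decision tree} for $T^b$ decides membership by querying coordinates of $z$ adaptively. Its \emph{depth} is the largest number of queries on a path.

\begin{lemma}\label{lem:switch}
Let $T$ be a zone, let $t\ge1$ be an integer, and let $b$ be uniform in $[h]^n$. With probability greater than $1-\Delta^{-t}$, the set $T^b$ has a decision tree of depth at most $t$.
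\end{lemma}
\begin{proof}
For each restriction of $T$, fix an ordered small family of kernels that covers its mixed vectors. We build a tree for $T^b$ in rounds. Let $I$ be the set of coordinates not yet queried. The vector $b$ and the answers so far fix $x_i$ for $i\notin I$, and so define a restriction. If no kernel in its family covers $b_I$, then $b_I$ is not mixed and we stop. Otherwise we take the first kernel that covers $b_I$ and query all its coordinates.

A \emph{transcript} is a sequence of kernels, each followed by answers on its coordinates, in which each kernel belongs to the family of the restriction defined by the earlier entries. This notion does not depend on $b$, because a kernel records the clusters of its own coordinates. The kernels of a transcript have disjoint coordinate sets.

Consider transcripts whose kernels have total size $j$. There are at most $2^j$ choices for the sequence of sizes, then at most $\Delta^{5j}$ for the kernels and $Q^j$ for the answers. A given transcript can occur in the tree only if all its kernels agree with $b$, which has probability $h^{-j}$. So the depth exceeds $t$ with probability at most
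\[
\sum_{j>t}\Big(\frac{2\Delta^5Q}{h}\Big)^j\le\sum_{j>t}\Delta^{-j}<\Delta^{-t}.\qedhere
\]
\end{proof}

\section{The Length of Exclusion Sequences}\label{sec:main}
\begin{theorem}\label{thm:main}
Let $k\ge1$ and $t\ge w$ be integers that satisfy one of the following conditions:
\begin{enumerate}
\item[(i)] $(k+1)t\le Q$;
\item[(ii)] $2t\le Q$ and $kt\,(2t/Q)^{w-1}<1$.
\end{enumerate}
Then every exclusion sequence of zones for $\mathbf{PH}(n,w,\Delta)$ with fan-in $k$ has length greater than $\Delta^t$.
\end{theorem}
\begin{proof}
Suppose that $T_1,\dots,T_s$ is such a sequence with $s\le\Delta^t$. By Lemma~\ref{lem:switch} there is a vector $b$ for which every $T_j^b$ has a decision tree of depth at most $t$. We work in the cell of $b$ and omit the superscript. In this cell a violation set is empty or has the form $\{z:z_i=a\text{ for all }i\in J\}$ with $|J|=w$. So it too has a decision tree of depth at most $t$.

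Call a partial assignment of colours \emph{legal} if it assigns at most $t$ coordinates and uses no colour $w$ times. Say that it \emph{forces} a set if all its completions lie in that set. Since $Q\ge2$, no legal assignment forces a violation set. The empty assignment forces $T_s$. Let $T_j$ be the first member that is forced by some legal assignment $\rho$. It lies in the union of sets $T'_1,\dots,T'_{k'}$ with $k'\le k$, none of which is forced by a legal assignment.

We claim that $\rho$ has a completion $z$ whose path in each of the $k'$ decision trees is legal. This gives a contradiction: $z$ lies in $T_j$, hence in some $T'_l$, and its path in the tree for $T'_l$ forces $T'_l$.

\emph{Case (i).} Run the trees one after another. Answer each coordinate that is not yet assigned with a colour that has not yet been used. At most $(k+1)t\le Q$ colours are needed, and no colour is used $w$ times. Complete the assignment arbitrarily.

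\emph{Case (ii).} At least $Q/2$ colours are unused by $\rho$. Give each unassigned coordinate one of these colours, independently and uniformly. Along the path in a given tree, the answers outside $\rho$ are at most $t$ independent uniform colours. The path is illegal only if $w$ of them coincide. This has probability at most
\[
\binom tw(2/Q)^{w-1}\le t(2t/Q)^{w-1}<1/k .
\]
So with positive probability all $k'$ paths are legal.
\end{proof}

A \emph{dynamic Positivstellensatz proof} is a list of polynomial inequalities $p\ge0$. Each is a constraint, a square, or a product or nonnegative combination of two earlier ones. Equations count as pairs of inequalities and may be multiplied by arbitrary polynomials. This is the system of \cite{GHP} with no bound on the degree and no Boolean axioms.

\begin{corollary}\label{cor:pc}
Let $n$ be large. Every dynamic Positivstellensatz proof of a positive lower bound for $\mathbf{PH}(n,2,n^4)$ contains a polynomial of degree above $n^4$ in some $x_i$, or has more than $n^{n-4}$ lines. This remains true if every sound rule with at most three premises is added.
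\end{corollary}
\begin{proof}
If all the degrees are at most $n^4$, then the sets $\{x\in\Omega:p<0\}$ are zones of type (a). They form an exclusion sequence of fan-in $3$, because a positive lower bound on $\tau$ fails on all of $\Omega$. Apply Theorem~\ref{thm:main}(i) with $Q=n-1$ and $t=\lfloor(n-1)/4\rfloor$, so that $\Delta^t\ge n^{n-4}$.
\end{proof}

\section{Branch-and-Cut for Polynomial Optimization}\label{sec:bc}

\subsection{Branching Trees}
A \emph{branch-and-cut proof} is a finite binary tree with the following data.
\begin{enumerate}
\item Each internal node has a disjunction $q_1\ge0\ \vee\ q_2\ge0$ that holds on $\Omega$. Each child receives one of the two inequalities.
\item Each node has a list of cuts, each derived from the inequalities \emph{available} at that point. These are the constraints, the branching inequalities and earlier cuts on the path from the root, and the free inequalities. An inequality is \emph{free} if it holds on all of $\Omega$.
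\item The last cut at each leaf is violated by every point of $\Omega$.
\end{enumerate}
A solver that certifies a positive lower bound by valid cuts and branching produces such a proof, since each leaf ends in infeasibility or in a positive bound on $\tau$. Free inequalities are not counted as cuts. They include the consistency equations of the moment matrix, the McCormick inequalities for the initial box, and all eigenvector cuts.

The tree may be very deep. The next lemma deals with this by the device used for tree-like resolution in \cite{BW}.

\begin{lemma}\label{lem:tree}
Consider a branch-and-cut proof with $s$ cuts. Suppose that each cut $p\ge0$ comes with a list of at most $e$ subsets of $\Omega$, ending with $\{p<0\}$. Suppose that each listed set lies in the union of at most $k$ sets, each earlier in that list or of the form $\{f<0\}$ with $f\ge0$ available. Then there is an exclusion sequence of fan-in $k$ and length at most $es$. Each of its members is the intersection of a listed set with at most $\log s$ branching inequalities.
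\end{lemma}
\begin{proof}
At each internal node, call a child with the smaller number of leaves \emph{light}, breaking ties arbitrarily, and call the other child \emph{heavy}. For a node $v$, let $R_v$ be the set of points of $\Omega$ that satisfy the branching inequalities of the light nodes on the path to $v$. There are at most $s$ leaves, so there are at most $\log s$ such inequalities.

Traverse the tree depth first, visiting light children first. At node $v$, append $R_v\cap Z$ to the sequence for each listed set $Z$ of each cut at $v$, in order.

When the subtree of $v$ is finished, $R_v$ has been appended. At a leaf this is because of the last cut. At an internal node, $R_v$ equals the set of its heavy child. In particular the sequence ends with $\Omega$.

It remains to check that, for each $f\ge0$ available at $v$, the set $R_v\cap\{f<0\}$ is empty or lies in one violation set or one earlier member. This is clear for constraints, free inequalities and branching inequalities of light nodes. For an earlier cut at a node $v'$ on the path, it follows from $R_v\subseteq R_{v'}$. Finally, let $f\ge0$ be the branching inequality of a heavy node on the path, with light sibling $v'$. The disjunction holds on $\Omega$, so $R_v\cap\{f<0\}\subseteq R_{v'}$, and the subtree of $v'$ is already finished.
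\end{proof}

\subsection{Cuts at Every Level}
In a proof of \emph{level} $r$, all cuts and branching inequalities are polynomials of degree at most $2r$ in the $N$ variables. Equivalently, they are linear in $X=m_rm_r^T$. We allow two kinds of cuts.

A \emph{product cut} has the form $\sum_l\sigma_lf_lf'_l\ge0$. Here $f_l\ge0$ and $f'_l\ge0$ are available, $\sigma_l$ is a polynomial that is nonnegative on $\Omega$, and each term has degree at most $4r$. This includes reformulation--linearization products and the dual certificates of linear and sum-of-squares relaxations.

An \emph{intersection cut} uses a simplicial cone $P'$ in the lifted space whose facets are available inequalities. It also uses an outer-product-free set $C$ with the apex $\bar X$ of $P'$ in its interior. The cut may be any linear inequality that is valid for $P'\setminus\operatorname{int}(C)$ and is violated by $\bar X$. This includes the strengthened cuts with negative step lengths of \cite{BCM}.

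Let $\hat C$ be the closure of $\{(\mu,\mu X):\mu\ge0,\ X\in C\}$. We say that $C$ has \emph{degree at most $e$} if membership in $\hat C$ is determined by the signs of polynomials whose degrees sum to at most $e$. A set given by one second-order cone constraint has degree at most $4$. The halfspaces, balls, conic hulls of balls and $2\times2$ cones of \cite{BCM} are all of this kind.

An intersection cut has as many premises as the lifted space has dimensions. We reduce this number to two.

\begin{lemma}\label{lem:conic}
For each intersection cut there are two vectors of polynomials, $U$ and $W$, with the following properties. Each is a sum of terms $ff'\omega$, where $f\ge0$ and $f'\ge0$ are available and $\omega\in\hat C$ is constant. Every point of $\Omega$ at which $U\in\hat C$ and $W\in\hat C$ satisfies the cut.
\end{lemma}
\begin{proof}
Let $f_1,f_2,\dots$ be the slacks of the facets of $P'$, and put $f_0=1$. Then
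\[
(1,X)=\sum_{j\ge0}f_j\omega_j ,
\]
where $\omega_0=(1,\bar X)$ and $\omega_j=(0,D_j)$ for the suitably scaled extreme rays $D_j$ of $P'$. Write the cut as $\varphi\le0$, where $\varphi=\sum_{j\ge0}\pi_jf_j$ and $\pi_0=1$.

Validity of the cut says that the points of $P'$ with $\varphi>0$ lie in $C$. Homogenizing and taking the closure, we find that $\sum_j\eta_j\omega_j\in\hat C$ whenever $\eta\ge0$ and $\sum_j\pi_j\eta_j\ge0$. Let $J_+=\{j:\pi_j\ge0\}$ and $J_-=\{j:\pi_j<0\}$. For $j\in J_+$ and $l\in J_-$, both $\omega_j$ and $\pi_j\omega_l-\pi_l\omega_j$ therefore lie in $\hat C$. Define
\[
U=\sum_{j\in J_+\setminus\{0\}}f_j\omega_j,\qquad
W=\sum_{j\in J_+,\ l\in J_-}f_jf_l(\pi_j\omega_l-\pi_l\omega_j).
\]
Put $\psi=\sum_{j\in J_+}\pi_jf_j$. Expanding $W$ gives the identity
\[
\psi\,(1,X)=\varphi\,\omega_0+\varphi\,U+W .
\]
Suppose that $U,W\in\hat C$ and $\varphi>0$. Since $\omega_0$ is interior to $\hat C$, so is the right-hand side. Hence $\psi>0$ and $X\in\operatorname{int}(C)$. This is impossible when $X$ is an outer product.
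\end{proof}

\begin{theorem}\label{thm:levels}
Let $n$ be large and let $r\ge1$ be arbitrary. Consider a level-$r$ branch-and-cut proof for $\mathbf{PH}(n,2,n^4)$ that uses product cuts and intersection cuts from sets of degree at most $n$. Then $n_r\ge2^{n^2}$, or the proof has at least $n^{n/4}$ cuts. There is a level-$1$ proof with $n^{O(n)}$ cuts.
\end{theorem}
\begin{proof}
If $r>n^2$, then $n_r=\binom{N+r}{r}\ge2^{n^2}$, because $N\ge n^2$. So suppose that $r\le n^2$ and that the proof has $s<n^{n/4}$ cuts. Let $M=n^{O(1)}$ be the number of constraints. At any point of the proof, at most $M+2s$ available inequalities are not free.

A product cut, and each of the vectors $U$ and $W$ of Lemma~\ref{lem:conic}, is a sum of terms $ff'\omega(x)$. Here $f\ge0$ and $f'\ge0$ are available, and $\omega(x)$ lies in a convex cone $\mathcal K$ for all $x\in\Omega$. The cone is $\mathbb R_+$ or $\hat C$. Absorb the free factors into $\omega$, and merge the terms that have the same remaining factors. At most $(M+2s+1)^2$ terms remain.

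Let $Z_l$ be the set of points of $\Omega$ at which the sum of the first $l$ terms is not in $\mathcal K$, so that $Z_0=\emptyset$. If the $l$th term has factors $f$ and $f'$, then
\[
Z_l\subseteq Z_{l-1}\cup\{f<0\}\cup\{f'<0\}.
\]
For a product cut, the last of these sets is the set on which the cut fails. An intersection cut fails only within the union of the last set for $U$ and the last set for $W$. So Lemma~\ref{lem:tree} applies with $k=3$ and $e=3(M+2s+1)^2$. It gives an exclusion sequence of length at most $48n^{3n/4}$.

The partial sums have degree at most $4r$. So each member of the sequence is determined by the signs of polynomials whose degrees sum to at most $4rn+2r\log s\le n^4$. It is therefore a zone of type (a). As in Corollary~\ref{cor:pc}, Theorem~\ref{thm:main}(i) shows that the length exceeds $n^{n-4}$. This is a contradiction.

For the upper bound, branch on $x_i\le v\ \vee\ x_i\ge v'$, with $v<v'$ consecutive in $A_i$, until every $x_i$ is fixed to a value $v_i$. There are $(Qh)^n=n^{O(n)}$ leaves. At each leaf, take a violated constraint \eqref{eq:coll} and add the products $(x_i-v_i)(v_i-x_i)\ge0$ for $i\in J$. The resulting cut $-(1-\tau)y_{L+1}\ge0$ fails on all of $\Omega$.
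\end{proof}

\subsection{Arbitrary Outer-Product-Free Sets and Other Liftings}
We now allow any cut that is implied on $\Omega$ by polynomially many available inequalities, however hard it is to find or to verify.

We also allow other lifted spaces. A \emph{lifting of length $\ell$} is a program with $\ell$ steps. Each step applies $+$, $-$, $\times$ or the sign function to variables, real constants or earlier results. Inequalities in the lifted space are linear in the variables and the results. This covers auxiliary variables for products, repeated squaring, and binary expansions.

\begin{theorem}\label{thm:general}
Fix integers $c,c'\ge1$, a number $\delta\in(0,1)$, and an integer $w>1+(c'+1)/\delta$. Let $n$ be large and $\Delta=n^{c+2}$. Consider a branch-and-cut proof for $\mathbf{PH}(n,w,\Delta)$ in which each cut is implied on $\Omega$ by at most $n^{c'}$ available inequalities. Suppose that either
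\begin{enumerate}
\item[(a)] all cuts and branching inequalities are polynomials of degree at most $n^c$, or
\item[(b)] all of them are linear in one lifting of length at most $n^c$.
\end{enumerate}
Then the proof has more than $2^{n^{1-\delta}}$ cuts.
\end{theorem}
\begin{proof}
Suppose that it has $s\le2^{n^{1-\delta}}$ cuts. Lemma~\ref{lem:tree}, with $e=1$, gives an exclusion sequence of fan-in $k=n^{c'}$ and length at most $s$. Each member is determined by at most $n+1$ inequalities.

In case (a), each member is a zone of type (a). In case (b), let $\theta$ list the coefficients of these inequalities and the constants of the program. On $\Omega$ the variables $y$ and $\tau$ are constants, so $\theta$ needs at most $(n+1)(2n^c+1)+2n^c\le\Delta$ entries. Once the outcomes of the sign steps are fixed, each result is an integer polynomial in $(x,\theta)$ of degree at most $2^{n^c}$ and norm at most $2^{2^{n^c}}$. The signs in Definition~\ref{def:zone}(b) thus determine these outcomes one after another, and then the truth of the inequalities. So each member is a zone of type (b).

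Let $t=\lceil n^{1-\delta}\rceil$. For large $n$ we have $2t\le Q$ and
\[
kt(2t/Q)^{w-1}=O\big(n^{c'+1-\delta(w-1)}\big)<1 .
\]
Theorem~\ref{thm:main}(ii) now gives $s>\Delta^t$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:allopf}
For every fixed level $r$ and every $\delta\in(0,1)$ there is a family of quadratically constrained programs, of size $n^{O(1)}$, on which level-$r$ branch-and-cut needs more than $2^{n^{1-\delta}}$ cuts. This holds even if, besides product cuts, it may add any linear inequality valid for $P'\cap S$, for any simplicial cone $P'$ of available inequalities.
\end{corollary}
\begin{proof}
Take $c=1$ in Theorem~\ref{thm:general}(a). The dimension of the lifted space is polynomial in $n$ and does not depend on $w$. A cut valid for $P'\cap S$ is implied on $\Omega$ by the facets of $P'$. By Carath\'eodory's theorem in the space of polynomials of degree at most $4r$, a product cut needs only polynomially many terms. So we can choose $c'$ first and $w$ afterwards.
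\end{proof}

In particular, the corollary covers the intersection cuts of all maximal outer-product-free sets, from all bases, whether feasible or not.

\subsection{Data of Polynomial Length}
At a fixed level the variables $y$ can be dispensed with. We replace the centres $u_j$ and $\epsilon$ by rational constants, and $y_{L+1}$ by $\epsilon^2$.

\begin{proposition}\label{prop:bits}
Fix $d\ge1$, and suppose that $\binom{n+d}{d}\le\Delta$. There are rationals $u_1,\dots,u_R,\epsilon$ of bit length $\Delta^{O(1)}$ for which Theorem~\ref{thm:main} holds, with zones replaced by sets determined by the signs of at most $\Delta$ polynomials of degree at most $d$. Hence Corollary~\ref{cor:allopf} holds for instances in the variables $x$ and $\tau$ alone, with data of polynomial length.
\end{proposition}
\begin{proof}
Let $I\subseteq[n]$ be nonempty, and put $D=\binom{|I|+d}{d}$. Take $D$ vectors of $[h]^I$, any two of which differ in every coordinate. Form the determinant of Lemma~\ref{lem:remez} for the monomials of degree at most $d$. The entries of the $D$ points are distinct indeterminates, so this is a nonzero integer polynomial in the $u_j$. Its degree is at most $d\Delta$.

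There are at most $2^nh^{n\Delta}$ such determinants. Their product with all the differences $u_j-u_{j'}$ has degree at most $2^{\Delta^{O(1)}}$. By the Schwartz--Zippel lemma, this product is nonzero at some point whose coordinates are multiples of $2^{-G}$ in $(0,1/2]$, where $G=\Delta^{O(1)}$. At this point each determinant has absolute value at least $2^{-Gd\Delta}$. Choose $\epsilon=2^{-\Delta^{O(1)}}$ so small that $(Q+1)\epsilon\le2^{-G}$ and Lemma~\ref{lem:remez} applies to all the determinants.

Let $p\ne0$ have degree at most $d$ in $x_I$, and consider the vectors whose box contains a zero of $p$. A maximal set of them that pairwise differ in every coordinate has fewer than $D\le\Delta$ members. So all of them are covered by at most $n\Delta$ kernels of size one. For $\Delta$ polynomials we need at most $\Delta^3$ kernels, which is a small family. This is the only property of zones used in Lemma~\ref{lem:switch} and Theorem~\ref{thm:main}.

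For the last claim, take $d=2r$ and $\Delta=n^{d+2}$, and repeat the proofs of Theorem~\ref{thm:general}(a) and Corollary~\ref{cor:allopf}.
\end{proof}

\section{Conclusions}\label{sec:conc}
We have shown that raising the moment level, adding cuts and branching do not together give short certificates for polynomial optimization. One explicit family needs exponential work at every level, even with the best choice of cuts and disjunctions. At a fixed level, the same is true with all outer-product-free sets available, so a complete classification of these sets would not remove the obstruction.

The results have limits. They do not cover dual or symmetry reductions, or unrestricted separation over the whole polyhedron as in the convergent procedure of \cite{BCM}. They count the moment matrix densely, and they bound the length of a lifting by a smaller polynomial than the number of constraints. A lifting that lists every cluster exposes the colours, and our argument says nothing about it. Finally, the argument needs clusters that are at least exponentially small. We have not proved corresponding bounds for $0/1$ problems or for a fixed feasibility tolerance, and these are the natural next questions.

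\end{document}
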